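\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ee}{{\bf e}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calH}{\mathcal H}
\newcommand{\calO}{\mathcal O}
\newcommand{\calS}{\mathcal S}
\newcommand{\calV}{\mathcal V}
\newcommand{\op}{\operatorname}
\newcommand{\Perf}{\calA_g^{\op{Perf}}}
\newcommand{\Ab}{\overline{\calA}_g}
\newcommand{\At}{\widetilde{\calA}_g}
\newcommand{\Ib}{\overline{I^{(g)}}}
\newcommand{\Sp}{\op{Sp}}
\newcommand{\GL}{\op{GL}}
\newcommand{\Sym}{\op{Sym}}
\newcommand{\grad}{\op{grad}}
\newcommand{\taut}{{\op{taut}}}
\newcommand{\tn}{\theta_{\rm null}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
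\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[The locus of singular odd two-torsion points]{The class of the locus of singular odd two-torsion points in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I^{(g)}\subset\calA_g$ be the locus of principally polarized abelian varieties whose theta divisor is singular at an odd two-torsion point. We compute the class of its closure in the Chow group of every toroidal compactification of $\calA_g$, for every $g$ and without any hypothesis. The formula involves the Hodge classes and the successive minima of quadratic forms on cosets of $2\ZZ^g$.

On the perfect cone compactification we evaluate the formula in terms of boundary strata, completely for $g\le6$ and on the matroidal locus for all $g$. The formula of Grushevsky and Hulek, stated for $g\le5$ and conjectural beyond, turns out to need additional terms for all $g\ge4$. Their formula for the tautological projection holds in every genus.

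We also show that for $g\ge5$ the locus $I^{(g)}$ has exactly two irreducible components, one of which generalizes the locus of intermediate Jacobians of cubic threefolds.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

The best understood part of the intersection theory of the moduli space $\calA_g$ of principally polarized abelian varieties (ppav) is the tautological ring. It is generated by the Chern classes $\lambda_i$ of the Hodge bundle $\EE$, and was determined by van der Geer \cite{vdg}. Canning, Molcho, Oprea and Pandharipande \cite{cmop} computed the projections to this ring of all loci of products. A projection forgets most of the boundary, however, and it is much harder to find the actual class of a cycle of higher codimension on a toroidal compactification.

Grushevsky and Hulek \cite{gh1} took up this problem for the locus $I^{(g)}$ of ppav whose theta divisor is singular at an odd two-torsion point. On a level cover this is the union of the zero loci of the gradients $F_m$ of the odd theta functions. They extended $F_m$ to a section of a twist of $\EE$ on the perfect cone compactification $\Perf$, and took the top Chern class. This gives the class of the closure $\Ib$ under two conditions. First, $I^{(g)}$ must have codimension $g$, as conjectured by Grushevsky and Salvati Manni \cite{gsm}. Second, the extended section must have no zeroes outside $\Ib$, which is \cite[Conjecture 3.5]{gh1}. The main theorem of \cite{gh1} is stated for $g\le5$, on the basis of a study of the strata of small codimension in \cite{gh2}, and is conditional for larger $g$.

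In this paper we compute $[\Ib]$ for all $g$. The second condition is false for $g\ge4$, because different components of $F_m$ vanish to different orders along the boundary, and no twist of $\EE$ accounts for this. We use instead the subsheaf of $\EE$ generated by the individual terms of the Fourier series of $F_m$. On a sufficiently fine compactification this is a vector bundle with computable Chern classes. Our main step is to show that $F_m$, as a section of it, vanishes in the expected codimension on \emph{every} boundary stratum. The proof needs no classification of cones.

We work over $\CC$. Chow groups have rational coefficients and are those of the stacks.

\section{Statement of results and further questions}

We give $I^{(g)}$ its reduced structure, and write $\tn^{(g)}\subset\calA_g$ for the theta-null divisor. The locus $I^{(g)}$ is empty for $g\le2$ and equals $\calA_1\times\tn^{(g-1)}$ for $g=3,4$. For $g=5$ it has one more component, the closure $IJ$ of the locus of intermediate Jacobians of cubic threefolds; see \cite{cmf,cm} and \cite[Section 2]{gh1}.

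For a toroidal compactification $\Ab$ let $p:\Ab(8)\to\Ab$ be the full level $8$ cover, and put $\bar p_*=p_*/|\Sp(2g,\ZZ/8\ZZ)|$. To an odd characteristic $m=(\ep,\de)$ we attach the coset $\Lambda_m=\ep+2\ZZ^g$. Let $Q$ be a positive semidefinite matrix with rational kernel, and write $Q[y]=y^tQy$. The \emph{successive minima} of $Q$ on $\Lambda_m$ are
$$
\mu_i^m(Q):=\min\big\{t\ \big|\ \dim\op{span}\{y\in\Lambda_m\mid Q[y]\le t\}\ge i\big\},\qquad 1\le i\le g.
$$
We call a toroidal compactification \emph{adapted} if all $\mu_i^m$ are linear on its cones, and its level $8$ cover is smooth and projective with simple normal crossings boundary. Every toroidal compactification has an adapted refinement (lemma \ref{lm:adapted}).

On the level $8$ cover of an adapted compactification $\mu_i^m$ defines a boundary divisor, denoted by the same symbol. At the standard cusp, its coefficient along the divisor $D_Q$ of the ray with primitive integral generator $Q$ is $\mu_i^m(Q)$. The other coefficients are given by the rule $\gamma(\mu_i^m)=\mu_i^{\gamma m}$ for $\gamma\in\Sp(2g,\ZZ)$. Our main result is the following.

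\begin{thm}\label{thm:main}
Let $g\ge1$, let $\Ab$ be any toroidal compactification, for instance $\Perf$, and let $\rho:\At(8)\to\Ab(8)$ be given by an adapted refinement. Then in $CH^g(\Ab)$
$$
[\Ib]=\sum_{m\ {\rm odd}}\bar p_*\rho_*\left[\frac{(1+\lambda_1+\dots+\lambda_g)\prod_{i=2}^g(1+\mu_1^m-\mu_i^m)}{1-\lambda_1/2+\mu_1^m}\right]_g,
$$
where $[\ \cdot\ ]_g$ is the part of degree $g$. Moreover, the closure of $I^{(g)}$ in $\At$ meets each stratum in pure codimension $g$, or not at all.
\end{thm}

We now specialize to $\Perf$. Its rays are spanned by squares $\ell^2$ of primitive linear forms. We call $\ell$, and the corresponding divisor, \emph{$m$-odd} or \emph{$m$-even} according to the parity of $\ell(\ep)$. Let $\kappa_m$ be the sum of the $m$-odd boundary divisors of $\Perf(8)$. Let $\beta_k^m$ be $4^k$ times the sum of the closed strata whose cone is $\langle\ell_1^2,\dots,\ell_k^2\rangle$ with the $\ell_j$ linearly independent and $m$-even; thus $\beta_0^m=1$. Finally put
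$$
P_k(x):=\sum_{i=0}^k\lambda_{k-i}\,x^i .
$$

\begin{thm}\label{thm:perf}
For $g\le6$ we have in $CH^g(\Perf)$
\begin{equation}\label{eq:perf}
[\Ib]=\sum_{m\ {\rm odd}}\ \sum_{k=0}^g(-1)^k\,\bar p_*\Big(\beta_k^m\,P_{g-k}\big(\tfrac{\lambda_1}{2}-\kappa_m\big)\Big).
\end{equation}
For every $g$ the same formula holds on the matroidal locus of $\Perf$.
\end{thm}

For $g\le6$ the products are taken on the smooth locus, whose complement has codimension at least $10$ by \cite{dhs}. The matroidal locus is recalled in section \ref{sec:comb}.

In the notation of \cite{gh1}, $\kappa_m$ is the pullback of $\frac14\sum_{n\in Z_m}\de_n$. So the expression in \cite[Theorem 1.3]{gh1} is the part $k=0$ of (\ref{eq:perf}). The other terms are needed already on the partial compactification by degenerations of torus rank one. We write $\Delta$ for the boundary class of $\Perf$, called $\sigma_1$ in \cite{gh1}.

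\begin{cor}\label{cor:part}
On the partial compactification of $\calA_g$ we have
\begin{multline}\label{eq:part}
[\Ib]=2^{2g-2}P_g\big(\tfrac{\lambda_1}2-\tfrac\Delta8\big)\\
+2^{g-1}(2^{g-1}-1)\Big(P_g\big(\tfrac{\lambda_1}2\big)-\tfrac\Delta2\,P_{g-1}\big(\tfrac{\lambda_1}2\big)\Big).
\end{multline}
For every $g\ge4$ this class differs from the one in \cite[Theorem 1.3]{gh1}, and \cite[Conjecture 3.5]{gh1} is false.
\end{cor}

Thus \cite[Theorem 1.3]{gh1} and \cite[Theorem 1.3]{gh2} have to be amended for $g=4,5$. Remark \ref{rem:check} confirms this by an independent computation. Our comparisons refer to the arXiv versions of these two papers. Their authors later corrected the list of cones in \cite{gh2}, as recorded in \cite{ght1}; we have not seen that correction.

The additional terms are orthogonal to the tautological ring. Hence the projection given conditionally in \cite[Theorem 1.4]{gh1} is always correct.

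\begin{thm}\label{thm:taut}
For every $g\ge2$ and every toroidal compactification
$$
[\Ib]^\taut=\frac{(-1)^{g-1}(g-1)!}{8\zeta(1-2g)}\lambda_g+2^{g-1}(2^g-1)P_g\big(\tfrac{\lambda_1}2\big).
$$
\end{thm}

To obtain the class of the reduced locus we have to control multiplicities. In doing so we find the irreducible components.

\begin{thm}\label{thm:comp}
The zero schemes $G_m\subset\calA_g(8)$ of the gradients are reduced of pure codimension $g$, and no two of them share a component. For $g\ge5$ the locus $I^{(g)}$ has exactly two irreducible components: $\calA_1\times\tn^{(g-1)}$ and one more, which we denote $IJ^{(g)}$.
\end{thm}

\begin{prop}\label{prop:IJ}
For every $g\ge5$
$$
[\overline{IJ^{(g)}}]^\taut=[\Ib]^\taut-\frac{(-1)^g\,2^{g-3}(2^{g-1}+1)}{12\,\zeta(1-2g)}\,(\lambda_1\lambda_{g-1}-\lambda_g).
$$
\end{prop}

For $g=5$ this recovers \cite[Proposition 1.5]{gh1}.

Several ideas come from earlier work. The use of a top Chern class is that of \cite{gh1}. In torus rank one our boundary equations are those of \cite{gsm}, where the components of $F_m$ are already divided by different powers of the boundary coordinate. Our bundle is locally a toric vector bundle given by filtrations, in the manner of Klyachko. In section \ref{sec:comp} we produce degenerations by intersecting with Hecke translates of $\calA_1\times\calA_{g-1}$, an idea found in \cite{iz,gmst}. The tangent space argument there is modelled on Keel and Sadun \cite{ks}.

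Two questions remain. For $g\ge7$ we do not expand the pushforward $\rho_*$ in terms of strata outside the matroidal locus, and we do not claim (\ref{eq:perf}) there. Also, for the two components separately we compute only the tautological projections.

\section{Theta gradients in toroidal coordinates}\label{sec:not}

Let $\calH_g$ be the Siegel space. Put $\ee(x)=\exp(2\pi ix)$ and $q^y:=\ee(\tau[y]/8)$ for $y\in\ZZ^g$. The theta function with characteristic $m=(\ep,\de)$ is
$$
\theta_m(\tau,z)=\sum_{y\in\Lambda_m}q^y\,\ee(y^tz/2+y^t\de/4).
$$
For odd $m$ its gradient at the origin is
\begin{equation}\label{eq:F}
F_m(\tau):=\grad_z\theta_m(\tau,0)=\pi i\sum_{y\in\Lambda_m}\ee(y^t\de/4)\,q^y\,y,
\end{equation}
and the terms of $y$ and $-y$ are equal.

For $\gamma\in\Sp(2g,\ZZ)$ let $J(\gamma,\tau)=C\tau+D$ be the automorphy factor of $\EE$. Up to a root of unity, $F_{\gamma m}(\gamma\tau)$ equals $(\det J)^{1/2}J\,F_m(\tau)$. On $\calA_g(8)$ the gradient is a section of $\EE\otimes L$, where $L$ is the line bundle of theta constants and $L^2=\det\EE$; see \cite[Section 2]{gh1}. Its zero scheme is $G_m$, and $p^{-1}(I^{(g)})=\bigcup_mG_m$ as sets.

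We recall the local structure of $\Ab(8)$ from \cite{amrt,fc}. Let $O_\sigma$ be a stratum whose cone $\sigma$ has rank $r$, and put $h=g-r$. After acting by $\Sp(2g,\ZZ)$ we may assume that it lies at the standard cusp, and that the forms in $\sigma$ involve only the first $r$ coordinates. We always transform $m$ accordingly. Write
$$
\tau=\begin{pmatrix}\omega&b^t\\ b&\tau'\end{pmatrix},\qquad y=(x,y')\in\ZZ^r\oplus\ZZ^h.
$$
Split $m$ into $(\bar\ep,\bar\de)$ of genus $r$ and $m'$ of genus $h$, and put $\bar\Lambda=\bar\ep+2\ZZ^r$.

Near a point of $O_\sigma$ a chart is an open subset of $T(\sigma)\times\CC^{h\times r}\times\calH_h$. Here $T(\sigma)$ is the affine toric variety of $\sigma$, for the torus of symmetric matrices $\omega$ modulo $8$ times the integral ones. The bundles $\EE$ and $L$ extend, and their standard frames trivialize them on the chart. The function $q^y$ is a unit times the character $\ee(\omega[x]/8)$, and has order $Q[y]$ along $D_Q$. So if $Q[y]\ge Q[\tilde y]$ for all $Q\in\sigma$, then $q^y/q^{\tilde y}$ is holomorphic. It is a unit if equality holds on all of $\sigma$, and vanishes on $O_\sigma$ otherwise.

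Two such charts at the same point differ by an element $\gamma$ of the parabolic subgroup of the cusp. Its block form gives a matrix $u\in\GL(r,\ZZ)$ with the following properties.
\begin{itemize}
\item[(C1)] $\gamma$ replaces $\bar\Lambda$ by $u\bar\Lambda$, and $Q$ by $Q\circ u^{-1}$.
\item[(C2)] The pullback of $\ee(\omega[ux]/8)$ is a unit times $\ee(\omega[x]/8)$.
\item[(C3)] $J(\gamma,\tau)$ is holomorphic and invertible on the chart, preserves $0\oplus\CC^h$, and induces $u$ on the quotient.
\end{itemize}

The stratum is a fibration
\begin{equation}\label{eq:fib}
O_\sigma\longrightarrow\calB\longrightarrow\calA_h(8).
\end{equation}
The second map is an abelian scheme with fibre coordinate $b$, whose fibre over a ppav $B$ is isogenous to $B^r$. The first is a torsor under a torus of dimension $\dim\sigma^\perp$, where $\sigma^\perp\subset\Sym^2\CC^r$ is the annihilator of $\sigma$.

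Summing over $y'$ in (\ref{eq:F}) shows that the first $r$ components of $F_m$ form the vector
\begin{equation}\label{eq:FJ}
\pi i\sum_{x\in\bar\Lambda}\ee\big(\omega[x]/8+x^t\bar\de/4\big)\,\theta_{m'}(\tau',bx/2)\,x .
\end{equation}

\section{Extension of the gradients by successive minima}

Fix an odd $m$ and write $\mu_i=\mu_i^m$. The set $\{y\in\Lambda_m\mid Q[y]\le t\}$ is invariant under translation by $2\ZZ^g\cap\ker Q$. So if it is non-empty, its span contains $\ker Q$. It follows that $\mu_i(Q)$ depends only on $Q$ and $\bar\Lambda$, and by (C1) the divisors $\mu_i^m$ are well defined. It also follows that on a cone of rank $r=g-h$
\begin{equation}\label{eq:ker}
\mu_1=\dots=\mu_h,\qquad\text{and}\qquad\mu_1=\mu_{h+1}\ \text{ if }\bar\ep\ne0 .
\end{equation}
We will use the elementary identity
\begin{equation}\label{eq:M}
M_k(Q):=\mu_1(Q)+\dots+\mu_k(Q)=\min\big(Q[y_1]+\dots+Q[y_k]\big),
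\end{equation}
where the minimum is over linearly independent $y_1,\dots,y_k\in\Lambda_m$.

\begin{lm}\label{lm:adapted}
Every admissible cone decomposition has an adapted refinement.
\end{lm}
\begin{proof}
Let $\sigma$ be generated by integral forms $Q_1,\dots,Q_n$. Each linear function on the right of (\ref{eq:M}) is determined on $\sigma$ by its values at the $Q_j$, which form a vector in $\ZZ_{\ge0}^n$. By Dickson's lemma only finitely many of these vectors are minimal for the componentwise order. Hence $M_k$ is the minimum of finitely many integral linear functions on $\sigma$.

Subdivide every cone into the common domains of linearity of the $M_k$, for all $k$ and all $\ep\ne0$. This is compatible with faces and with $\GL(g,\ZZ)$, so the result is admissible. By \cite{amrt,fc} it has a smooth projective refinement with simple normal crossings boundary.
\end{proof}

\begin{lm}\label{lm:basis}
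Suppose that all $\mu_i$ are linear on $\sigma$. Then there are linearly independent $y_1,\dots,y_g\in\Lambda_m$ with $Q[y_i]=\mu_i(Q)$ for all $Q\in\sigma$. If $y=\sum c_iy_i\in\Lambda_m$ and $c_k\ne0$, then $Q[y]\ge\mu_k(Q)$ for all $Q\in\sigma$.
\end{lm}
\begin{proof}
Choose the $y_i$ so that they realize the successive minima at one point of the relative interior of $\sigma$. The function $Q[y_1]+\dots+Q[y_k]-M_k(Q)$ is linear and non-negative on $\sigma$, and vanishes at that point. So it vanishes identically, which proves the first claim. For the second, apply (\ref{eq:M}) to the independent vectors $y_1,\dots,y_{k-1},y$.
\end{proof}

\begin{prop}\label{prop:V}
On the union of the strata of $\Ab(8)$ on whose cones all $\mu_i$ are linear, the sections $q^yy$, for $y\in\Lambda_m$, generate a well-defined subsheaf $\calV_m\subset\EE$. It is locally free with basis $q^{y_1}y_1,\dots,q^{y_g}y_g$. It equals $\EE$ on $\calA_g(8)$, and is compatible with pullback to refinements. The gradient $F_m$ extends to a section $s_m$ of $\calV_m\otimes L$.
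\end{prop}
\begin{proof}
On a chart we have $q^yy=\sum_i c_i\,(q^y/q^{y_i})\,q^{y_i}y_i$, and the coefficients are holomorphic by lemma \ref{lm:basis}. So the $q^{y_i}y_i$ form a basis, and they remain one on a refinement.

The $q^y$ with the same $x$ differ by units. Hence the sheaf can also be written as
$$
\sum_{x\in\bar\Lambda}\ee(\omega[x]/8)\,\calO\otimes(\CC x\oplus\CC^h),
$$
which by (C1)--(C3) does not depend on the chart at a given point. Passing to the chart of a face of $\sigma$ involves only a substitution in $\GL(g,\ZZ)$, under which the generators $q^yy$ correspond. So the local sheaves glue.

By (\ref{eq:F}), the coordinates of $F_m$ in the above basis are series of holomorphic terms which converge locally uniformly off the boundary. By the maximum principle they converge on the whole chart.
\end{proof}

\begin{prop}\label{prop:chern}
On an adapted compactification $\At(8)$
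$$
c\big(\calV_m(\mu_1)\big)=c(\EE)\prod_{i=2}^g(1+\mu_1-\mu_i).
$$
\end{prop}
\begin{proof}
Put $\calV^k:=\calV_m+\EE(-\mu_k)$, so that $\calV^1=\EE(-\mu_1)$ and $\calV^g=\calV_m$. A local basis of $\calV^k$ consists of the $q^{y_i}y_i$ for $i\le k$ and the $q^{y_k}y_i$ for $i>k$. Therefore
$$
\calV^k/\calV^{k+1}=T_k(-\mu_k),
$$
where $T_k$ is a vector bundle of rank $g-k$ on the effective divisor $E_k:=\mu_{k+1}-\mu_k$. Locally $T_k$ is the quotient of $\EE|_{E_k}$ by $y_1,\dots,y_k$.

We claim that $T_k$ is trivial on each irreducible component $D_Q$ of $E_k$. Since $\mu_k(Q)<\mu_{k+1}(Q)$, the span $W$ of $y_1,\dots,y_k$ is the span of all $y\in\Lambda_m$ with $Q[y]\le\mu_k(Q)$. So it depends only on $Q$, and contains $\ker Q$. For a change of chart of level $8$ along the open stratum of $D_Q$, the matrix $u$ is an isometry of a positive definite form and is congruent to $1$ modulo $8$. Hence $u=1$. By (C3) the linear forms vanishing on $W$ are then single-valued sections of $T_k^\vee$ on the open stratum. In a chart at any other point of the smooth divisor $D_Q$ they are again constant linear forms. So they trivialize $T_k^\vee|_{D_Q}$.

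Write $E_k=D_1+\dots+D_n$ as a sum of prime divisors, with repetitions. Then $T_k$ has a filtration with quotients $T_k|_{D_a}(-D_1-\dots-D_{a-1})$. By the claim, $[T_k]=(g-k)[\calO_{E_k}]$ in $K$-theory. Thus
$$
[\calV^k]-[\calV^{k+1}]=(g-k)\big([\calO(-\mu_k)]-[\calO(-\mu_{k+1})]\big).
$$
Summing over $k$ and twisting by $\mu_1$ gives
$$
[\calV_m(\mu_1)]=[\EE]+\sum_{i=2}^g\big([\calO(\mu_1-\mu_i)]-[\calO]\big).\qedhere
$$
\end{proof}

\section{Zeroes on the boundary strata}

The equations of $s_m$ on a stratum will be handled by the following piece of linear algebra.

\begin{lm}\label{lm:lin}
Let $0=W_0\subset W_1\subset\dots\subset W_s=\CC^r$ be subspaces. For each $j$ let $S_j\subset W_j$ be a non-empty finite set of pairwise non-proportional non-zero vectors spanning $W_j/W_{j-1}$. Let $c_x\in\CC$ be numbers with
$$
\sum_{x\in S_j}c_x\,x\in W_{j-1}\qquad(1\le j\le s).
$$
Let $U$ be the span of the $x\in\bigcup S_j$ with $c_x=0$. Let $N$ be the span of the matrices $xx^t-\tilde x\tilde x^t$ with $x,\tilde x$ in the same $S_j$. Then $\dim N+\dim U\ge r$.
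\end{lm}
\begin{proof}
For $x\in S_j$ the rational functions $v\mapsto1/x^tv$ have distinct poles, so they are linearly independent. We can thus choose $v\in\CC^r$ such that all $x^tv\ne0$, and such that $d_j:=\sum_{x\in S_j}c_x/x^tv$ is non-zero whenever some $c_x$ with $x\in S_j$ is non-zero.

Put $R:=Nv+U\subset\CC^r$. It suffices to show by induction that $W_j\subset R$. Assume $W_{j-1}\subset R$. By the definition of $N$, the vectors $(x^tv)\,x$ for $x\in S_j$ all have the same class $w$ in $\CC^r/R$. If one of the $c_x$ is zero, then this $x$ lies in $U$, and $w=0$. Otherwise the given relation reads $d_jw=0$, and again $w=0$. Hence $S_j\subset R$, and so $W_j\subset R$.
\end{proof}

\begin{prop}\label{prop:codim}
Let $O_\sigma$ be a stratum of $\Ab(8)$ on whose cone all $\mu_i^m$ are linear. Then every component of the zero locus of $s_m|_{O_\sigma}$ has codimension $g$ in $O_\sigma$.
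\end{prop}
\begin{proof}
The codimension is at most $g$, the rank of $\calV_m$. An adapted refinement has a stratum mapping isomorphically onto $O_\sigma$, so we may assume that $\Ab$ is adapted.

Suppose that a component $Z$ has codimension less than $g$, and choose such a pair $(O_\sigma,Z)$ with $\dim\sigma$ maximal. Then $Z$ is compact. Indeed, $\overline{O_\sigma}\setminus O_\sigma$ is a Cartier divisor in $\overline{O_\sigma}$. So a component of $\overline Z\setminus Z$ would have dimension $\dim Z-1$, and would give a zero locus of codimension less than $g$ in a smaller stratum.

We next find equations for $Z$. Use the notation of section \ref{sec:not}, and fix $Q$ in the relative interior of $\sigma$, so that $Q$ is positive definite on $\RR^r$. Let $t_1<\dots<t_s$ be the values of $t$ at which the span of $\{x\in\bar\Lambda\mid Q[x]\le t\}$ increases. Let $W_1\subset\dots\subset W_s=\CC^r$ be the corresponding spans, and $W_0=0$. Let $S_j$ contain one vector from each pair $\pm x\in\bar\Lambda\setminus W_{j-1}$ with $Q[x]=t_j$. These vectors span $W_j/W_{j-1}$, and no two are proportional.

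Fix $j$. Let $x_i\in\bar\Lambda$ be the projection of $y_i$, and let $k$ be the least index with $x_k\notin W_{j-1}$. A vector $y\in\Lambda_m$ with projection $x\notin W_{j-1}$ involves some $y_i$ with $i\ge k$. By lemma \ref{lm:basis},
$$
Q'[x]\ge Q'[x_k]\qquad\text{for all }Q'\in\sigma\text{ and }x\in\bar\Lambda\setminus W_{j-1}.
$$
In particular $Q[x_k]=t_j$. Since $Q$ is an interior point, equality holds on all of $\sigma$ exactly when $\pm x\in S_j$. It follows that
\begin{equation}\label{eq:perp}
xx^t-\tilde x\tilde x^t\in\sigma^\perp\qquad\text{for }x,\tilde x\in S_j .
\end{equation}
Let $\phi$ be a linear form on $\CC^r$ vanishing on $W_{j-1}$. By the same inequality, $\ee(-\omega[x_k]/8)\,\phi$ is a holomorphic linear form on $\calV_m$. Apply it to $s_m$ using (\ref{eq:FJ}), and restrict to $O_\sigma$. Only the terms with $\pm x\in S_j$ survive. So at every point of $Z$
\begin{equation}\label{eq:rel}
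\sum_{x\in S_j}c_x\,x\in W_{j-1},\qquad c_x=(\text{a unit})\cdot\theta_{m'}(\tau',bx/2).
\end{equation}

Let $U$ be the span of those $x\in\bigcup S_j$ for which $\theta_{m'}(\tau',bx/2)$ vanishes identically on $Z$. (If $h=0$, then $\theta_{m'}=1$ and $U=0$.) Apply lemma \ref{lm:lin} to (\ref{eq:rel}) at a general point of $Z$. With (\ref{eq:perp}) it gives
$$
\dim\sigma^\perp\ge r-\dim U .
$$

Now count dimensions in (\ref{eq:fib}). The image of $Z$ in $\calA_h(8)$ is compact. By van der Geer's theorem \cite{vdg}, a compact subvariety of $\calA_h$ has codimension at least $h$. Choose $\dim U$ independent vectors among the $x$ which define $U$. The points $bx/2$ then give a surjective homomorphism from the fibre of $\calB$ over $B$ to $B^{\dim U}$, and on $Z$ each of these points lies on a theta divisor. Hence the image of $Z$ in $\calB$ has codimension at least $h+\dim U$. Finally, $Z$ is compact and $O_\sigma\to\calB$ is affine, so $Z$ is finite over its image. Therefore
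$$
\op{codim}_{O_\sigma}Z\ \ge\ h+\dim U+\dim\sigma^\perp\ \ge\ h+r=g,
$$
a contradiction.
\end{proof}

\begin{cor}\label{cor:Gm}
The scheme $G_m$ has pure codimension $g$. On an adapted compactification its closure $\overline{G_m}$ is the zero scheme of $s_m$, and $[\overline{G_m}]$ is the expression $[\ \cdot\ ]_g$ of theorem \ref{thm:main}.
\end{cor}
\begin{proof}
By proposition \ref{prop:codim} the zero scheme of $s_m$ has pure codimension $g$ and no component in the boundary. It is a local complete intersection, so it has no embedded points and equals $\overline{G_m}$. By \cite[Section 14.1]{fu} its class is
$$
c_g(\calV_m\otimes L)=\sum_{i=0}^gc_{g-i}\big(\calV_m(\mu_1)\big)\big(\tfrac{\lambda_1}2-\mu_1\big)^i .
$$
Now apply proposition \ref{prop:chern}.
\end{proof}

\section{The irreducible components}\label{sec:comp}

It remains to show that the cycle $\sum_m[G_m]$ is reduced. We do this by degenerating each component to torus rank one.

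\begin{prop}\label{prop:rank1}
Let $g\ge4$, and let $Z$ be an irreducible component of $G_m$. Then the closure of $Z$ in $\Perf(8)$ meets the open stratum of an $m$-odd boundary divisor.
\end{prop}
\begin{proof}
We may assume $\ep_1=1$. Let $\tilde Z\subset\calH_g$ be the smooth locus of the reduced preimage of $Z$. It has codimension $g$.

\emph{Step 1: a transverse direction.} For $0\ne x\in\CC^g$ let $T_x$ be the space of symmetric matrices $\xi$ with $\xi x=0$. Its annihilator is $x\cdot\CC^g\subset\Sym^2\CC^g$. We claim that some tangent space of $\tilde Z$ is transverse to some $T_x$.

Otherwise every conormal space $N$ contains, for every $x$, a non-zero quadric divisible by $x$. A quadric has at most two linear factors and $\dim\PP N=g-1$, so all members of $N$ are reducible. By Bertini's theorem $N$ has a fixed factor or consists of binary forms. As $g\ge4$, we get $N=x_0\cdot\CC^g$, where locally $x_0$ is a holomorphic function on $\tilde Z$.

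Thus $d\tau\cdot x_0=0$ on $\tilde Z$. Taking the exterior derivative gives $\xi\,\partial_\eta x_0=\eta\,\partial_\xi x_0$ for all $\xi,\eta\in T_{x_0}$. Let $H=\{a\mid a^tx_0=0\}$, and take $\xi=aa^t$ and $\eta=cc^t$ with $a,c\in H$ independent. We obtain $a^t\partial_\eta x_0=0$. Varying $a$ gives $\partial_\eta x_0\in\CC x_0$. Such $\eta$ span $T_{x_0}$, so the line $\CC x_0$ is locally constant.

Hence $F_m(\tau+saa^t)=0$ for $\tau\in\tilde Z$, $a\in H$ and small $s$. By the heat equation $\partial_a^{2k}\grad\theta_m(\tau,0)=0$ for all $k$. The derivatives of odd order vanish by parity. So $\grad\theta_m(\tau,\cdot)$, and with it $\theta_m(\tau,\cdot)$, vanishes on the hyperplane $H$. This is impossible, since a theta divisor is reduced.

\emph{Step 2: torus rank at most two.} The tangent space of $\{t\}\times\calH_{g-1}$ is $T_{e_1}$. The group $\Sp(2g,\RR)$ is transitive on $\calH_g$, and the stabilizer $U(g)$ of a point is transitive on the spaces $T_x$. So for some $\gamma\in\Sp(2g,\RR)$ the translate $\gamma(\{t\}\times\calH_{g-1})$ meets $\tilde Z$ transversally at some point. This is an open condition on $\gamma$. By weak approximation we may take $\gamma\in\Sp(2g,\QQ)$, integral at $2$ and congruent to $1$ modulo $2$. Let $l_0\subset\QQ^{2g}$ be the isotropic line of the standard cusp of rank one. The primitive generators of $l_0$ and $\gamma l_0$ agree modulo $2$, so $\gamma l_0$ defines an $m$-odd divisor.

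For a suitable level $n$, the restriction of $\gamma$ to $\calH_1\times\calH_{g-1}$ induces a morphism $f:\calA_1(n)\times\calA_{g-1}(n)\to\calA_g(8)$, which extends to the Satake compactifications. By transversality $f^{-1}(Z)$ has a component of codimension $g$ dominating $\calA_1(n)$. The fibre of its closure over the cusp $i\infty$ has dimension $\binom g2-g$. For $g\ge4$ this exceeds $\binom{g-2}2=\dim\calA_{g-3}$. So the fibre contains a point of torus rank at most one in the second factor. Its image under $f$ lies in the boundary component of an isotropic subspace of dimension at most two containing $\gamma l_0$. Consequently the closure $\overline Z\subset\Perf(8)$ contains a point of a stratum $O_\sigma$ with $r\le2$ and $\bar\ep\ne0$.

\emph{Step 3: torus rank one.} If $r=1$ we are done. If $r=2$ we may assume that $\bar\ep=(1,1)$, and that $\sigma$ is a face of the cone of forms $a_1x_1^2+a_2x_2^2+a_3(x_1-x_2)^2$. On this cone
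$$
\mu_1=\dots=\mu_{g-1}=a_1+a_2,\qquad \mu_g=a_1+a_2+4a_3,
$$
the minima being attained at $x=(1,1)$ and $x=(1,-1)$. So proposition \ref{prop:codim} applies to all strata near our point. One of the divisors $D$ through the point is $m$-odd. The intersection $\overline Z\cap D$ has codimension $g$ in $D$, so it is not contained in the smaller strata of $D$.
\end{proof}

Let $D^0$ be the open stratum of the standard divisor, let $\ep_1=1$, and put $h=g-1$. Near $D^0$ we have $\calV_m=\EE(-D^0)$. By (\ref{eq:F}), the zero scheme of $s_m|_{D^0}$ is given by
\begin{equation}\label{eq:S}
\theta_{m'}(\tau',b/2)=0,\qquad\grad\theta_{m'}(\tau',b/2)=0,
\end{equation}
as in \cite{gsm}. These are the local equations of the space $\calS$ of pairs consisting of a ppav $(B,\Theta)$ of dimension $h$ and a singular point $z$ of $\Theta$.

For $h\ge4$ the following is known from \cite{de}, \cite[Theorems 2.1 and 2.4]{cvdg1} and \cite[Corollary 8.12]{cvdg2}; see also \cite[Section 1]{fgsv}. The space $\calS$ has exactly three irreducible components, all of the expected dimension.
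\begin{itemize}
\item $\calS_{\rm null}$ consists of even two-torsion points, and maps onto $\tn^{(h)}$. For a general member, $z$ is the only singularity of $\Theta$, and is an ordinary double point.
\item $\calS'$ maps onto the other component $N_0'$ of the Andreotti--Mayer divisor. For a general member, the singularities of $\Theta$ are two ordinary double points $\pm z$.
\item $\calS_{\rm dec}$ maps onto $\calA_1\times\calA_{h-1}$. Here $z$ lies in the product of the theta divisors of the two factors.
\end{itemize}

\begin{lm}\label{lm:S}
Let $h\ge4$. At a general point of each component of $\calS$ the scheme $\calS$ is smooth, $\Theta$ has no point of multiplicity three or more, and $z+\eta$ is not a singular point of $\Theta$ for any $0\ne\eta\in B[2]$.
\end{lm}
\begin{proof}
At an ordinary double point $\calS$ is smooth by the heat equation. Along $\calS_{\rm dec}$ write $\theta=\vartheta(z_1)\psi(z_2,\dots,z_h)$ with $\vartheta$ odd, and put $w_j=\tau'_{1j}/2\pi i$ for $j\ge2$. Up to the factor $\vartheta'(0)$, the differentials of $\theta$, of $\partial_i\theta$ for $i\ge2$, and of $\partial_1\theta$ are
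$$
\sum_j\partial_j\psi\,dw_j,\qquad\partial_i\psi\,dz_1+\sum_j\partial_i\partial_j\psi\,dw_j,\qquad d\psi .
$$
They are independent where the bordered Hessian of $\psi$ is invertible. This is where the Gauss map of $\{\psi=0\}$ is unramified, which is the case at a general point.

The second claim is clear from the list. The third is clear for $\calS_{\rm null}$. It holds for $\calS_{\rm dec}$ because no non-zero translation preserves a theta divisor. For $\calS'$ it suffices to find one point with $4z\ne0$. A hyperelliptic Jacobian of genus $h$ is indecomposable, and the singular locus of its theta divisor has dimension $h-3>0$. A non-torsion point of that locus lies neither in $\calS_{\rm null}$ nor in $\calS_{\rm dec}$, so it lies in $\calS'$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:comp}]
The codimension is given by corollary \ref{cor:Gm}. A generically reduced local complete intersection is reduced, so we need only consider general points.

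For $g\le2$ there is nothing to prove. For $g=3,4$ a general member of $\calA_1\times\tn^{(g-1)}$ has a unique triple point on its theta divisor. The tangent cone is $z_1$ times a non-degenerate quadric in $z_2,\dots,z_g$. The partial derivatives of this cubic are independent, so by the heat equation $G_m$ is smooth there.

Let $g\ge5$, and let $Z$ be a component of $G_m$. By proposition \ref{prop:rank1} we may assume that $\ep_1=1$ and that $\overline Z$ meets $D^0$. For dimension reasons $\overline Z$ contains a component of (\ref{eq:S}). Let $(\tau',b)$ be a general point of it. By lemma \ref{lm:S} the scheme (\ref{eq:S}) is smooth there, hence so is $\overline{G_m}$. Thus $G_m$ is generically reduced along $Z$, and $\overline Z$ is the only component of $\overline{G_m}$ through this point.

Suppose that also $Z\subset G_n$ with $n\ne m$. If $D^0$ is $n$-even, then $n'$ is odd and
\begin{equation}\label{eq:even}
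F_n|_{D^0}=\big(0,F_{n'}(\tau')\big).
\end{equation}
Then $\Theta$ has a point of multiplicity at least three. If $D^0$ is $n$-odd, then $n'\ne m'$, because parity determines the entry $\de_1$. By (\ref{eq:S}) two singular points of $\Theta$ then differ by a non-zero two-torsion point, one of them being $z$. Both cases contradict lemma \ref{lm:S}.

To count components, associate to a triple $(m,\tau',b)$ with $\ep_1=1$ the abelian variety $B$ together with the divisor $\{z\mid\theta_{m'}(\tau',z+b/2)=0\}$. The stabilizer of the cusp in $\Sp(2g,\ZZ)$ acts through $\Sp(2h,\ZZ)$, and by the translations $b\mapsto b+\tau'k+l$, which add $(k,l)$ to $m'$. So two triples give isomorphic pairs exactly when they are conjugate. Each component of $\calS$ therefore determines a single component of $I^{(g)}$, and we have seen that all components of $I^{(g)}$ arise in this way.

The component $\calA_1\times\tn^{(h)}$ accounts for $\calS_{\rm null}$, by degenerating the elliptic factor. It also accounts for $\calS_{\rm dec}$, by degenerating the other factor: the leading Fourier--Jacobi coefficient of a theta constant with $\ep_1=1$ is a theta function evaluated at $b/2$. Its Satake closure meets $\calA_h$ inside $\tn^{(h)}\cup(\calA_1\times\calA_{h-1})$, which does not contain $N_0'$. Hence $\calS'$ gives exactly one further component.
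\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Over $\calA_g$ the map $p$ is \'etale of degree $|\Sp(2g,\ZZ/8\ZZ)|$. By theorem \ref{thm:comp} we have $p^*[I^{(g)}]=\sum_m[G_m]$ as cycles. Taking closures gives $[\Ib]=\sum_m\bar p_*\rho_*[\overline{G_m}]$, and the formula follows from corollary \ref{cor:Gm}. The last statement is proposition \ref{prop:codim}.
\end{proof}

\section{Projection to the tautological ring}

The projection $\alpha^\taut$ is the tautological class having the same intersection numbers as $\alpha$ with all polynomials in the $\lambda_i$. It is linear over the tautological ring and unchanged by pushforward from a refinement, so we may work on $\Perf$. We use three facts from \cite[Lemmas 4.1, 4.2 and Proposition 4.3]{gh1}, which do not depend on the class formula there.
\begin{itemize}
\item[(T1)] A class of codimension less than $g$ supported on the boundary projects to zero.
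\item[(T2)] A class of codimension $g$ supported in torus rank at least two projects to zero.
\item[(T3)] $[\Delta^g]^\taut=-2^{g-1}(g-1)!\,\lambda_g/\zeta(1-2g)$.
\end{itemize}

\begin{proof}[Proof of corollary \ref{cor:part}]
Over the partial compactification $\rho$ is an isomorphism, the boundary divisors are disjoint, and their sum is $p^*\Delta/8$. Along an $m$-odd divisor all $\mu_i$ equal $1$. Along an $m$-even one, $\mu_1=\dots=\mu_{g-1}=0$ and $\mu_g=4$. Hence
$$
[\overline{G_m}]=P_g\big(\tfrac{\lambda_1}2-\kappa_m\big)-\beta_1^m\,P_{g-1}\big(\tfrac{\lambda_1}2\big).
$$
A given divisor is $m$-odd for $2^{2g-2}$ odd characteristics, and $m$-even for the other $2^{g-1}(2^{g-1}-1)$. Summing over $m$ gives (\ref{eq:part}).

The class in \cite{gh1} exceeds (\ref{eq:part}) by $2^{g-2}(2^{g-1}-1)\,\Delta\,P_{g-1}(\lambda_1/2)$. To see that this is non-zero for $g\ge4$, intersect on $\Perf$ with $\lambda_{g-1}\lambda_1^{n}\Delta^{g-1}$, where $n=(g-1)(g-4)/2$. The result depends only on the restriction to the partial compactification, since $\lambda_{g-1}$ vanishes in torus rank at least two \cite{cmop}. By (T3) it is a non-zero multiple of $\lambda_g\lambda_{g-1}\lambda_1^nP_{g-1}(\lambda_1/2)$. This number is positive by Hirzebruch--Mumford proportionality, as the $\lambda_i$ correspond to Schubert classes, $\lambda_1$ to an ample class, and $\lambda_g\lambda_{g-1}\ne0$.

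Finally, along an $m$-even divisor the section used in \cite{gh1} is $F_m$ itself. By (\ref{eq:even}) it vanishes on the whole preimage of $G_{m'}\subset\calA_{g-1}(8)$. For $g\ge4$ this is a non-empty subset of the boundary, of codimension $g$ in $\Perf(8)$. The boundary of $\Ib$ has codimension $g+1$, so the zero locus is strictly larger than $p^{-1}(\Ib)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:taut}]
By (T2) we may project the right side of (\ref{eq:part}), read on $\Perf$. By (T1) the terms of degree $j$ in $\Delta$ with $0<j<g$ project to zero. What remains is
$$
2^{g-1}(2^g-1)P_g\big(\tfrac{\lambda_1}2\big)+(-1)^g2^{-g-2}\Delta^g,
$$
and we apply (T3).
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:IJ}]
We follow the computation for $g=5$ in \cite[Section 8]{gh1}. Let $\iota:\calA_1^{\op{Perf}}\times\calA_{g-1}^{\op{Perf}}\to\Perf$ be the product map, and put $c=(-1)^g/(12\,\zeta(1-2g))$. Then $(\iota_*1)^\taut=c\lambda_{g-1}$ by \cite{cmop}, and $\iota_*(\lambda_1\times1)^\taut=c\lambda_g$ by \cite{vdg}. Since $\iota^*\lambda_1=\lambda_1\times1+1\times\lambda_1$, we get
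$$
\iota_*(1\times\lambda_1)^\taut=c\,(\lambda_1\lambda_{g-1}-\lambda_g).
$$
The closure of $\tn^{(g-1)}$ has class $2^{g-3}(2^{g-1}+1)\lambda_1$ plus a multiple of $\Delta$. By (T1) in genus $g-1$, the class $\iota_*(1\times\Delta)$ projects to zero. This gives the projection of the product component, which we subtract using theorem \ref{thm:comp}.
\end{proof}

\section{Combinatorics of the matroidal boundary}\label{sec:comb}

A perfect cone $\langle\ell_1^2,\dots,\ell_d^2\rangle$ is \emph{matroidal} if in a suitable integral basis the $\ell_j$ form a totally unimodular matrix. Such cones are simplicial, and their strata form an open subset of $\Perf$, the matroidal locus \cite{mv}. All perfect cones of dimension at most four are matroidal \cite{ght1}.

Fix $m$ and drop it from the notation. Let $X\subset\Perf(8)$ be either the matroidal locus or, when $g\le6$, the union of the strata of codimension at most $g$. In the second case $X$ is smooth \cite{dhs} and $CH^g(X)=CH^g(\Perf(8))$.

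Piecewise polynomial functions on the cone complex define operational Chow classes, compatibly with products, refinements and restriction to open unions of strata \cite{mps,mr}. Write the points of a cone of $X$ as $\sum a_j\ell_j^2$. Then $\kappa$ is the sum of the $a_j$ with $\ell_j$ odd. Likewise $\beta_k=\sum_K\prod_{j\in K}4a_j$, where $K$ runs over the sets of $k$ indices for which the $\ell_j$ are even and independent.

\begin{lm}\label{lm:push}
Let $f$ and $f_0$ be homogeneous piecewise polynomials of degree $k$, on the refinement and on the cones of $X$ respectively. Suppose that they agree on all cones of $X$ of dimension less than $k$. Then $\rho_*f-f_0$ is a linear combination of the closed strata of the $k$-dimensional cones on which $f\ne f_0$.
\end{lm}
\begin{proof}
Remove these strata, and all strata of codimension greater than $k$. On the remaining open set the class vanishes. Now use the excision sequence.
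\end{proof}

Put $u_i=\mu_i-\kappa$, and let $e_k(u)$ be the $k$-th elementary symmetric function of $u_1,\dots,u_g$. We have $u_1\ge0$. Moreover $u_1$ vanishes on the rays $\ell^2$, so
\begin{equation}\label{eq:exc}
\rho_*u_1=0 .
\end{equation}
Call a cone of $X$ \emph{good} if $u_1=0$ on it. This is the case if some $y\in\Lambda_m$ has $\ell_j(y)\in\{0,\pm1\}$ for all $j$.

\begin{lm}\label{lm:good}
Matroidal cones are good. On a good cone of dimension at most $k$ we have $e_k(u)=\beta_k$, except possibly when the cone is non-matroidal of rank $k$ and $\bar\ep=0$.
\end{lm}
\begin{proof}
For a matroidal cone consider the polyhedron
$$
\big\{v\in\RR^g\ \big|\ \lfloor\ell_j(\ep)/2\rfloor\le\ell_j(v)\le\lceil\ell_j(\ep)/2\rceil\ \text{ for all }j\big\}.
$$
It contains $\ep/2$. By total unimodularity (the Hoffman--Kruskal theorem) it contains an integral point $v$. Then $y=\ep-2v$ has all $\ell_j(y)\in\{0,\pm1\}$.

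Now take a good cone of dimension at most $k$ and of rank $r$. If $r<k$, then $\beta_k=0$, and $e_k(u)=0$ by (\ref{eq:ker}). Let $r=k$. If $\bar\ep\ne0$, then again $e_k(u)=0$ by (\ref{eq:ker}). Also $\kappa=\mu_1\ne0$, so one of the $k$ forms $\ell_j$ is odd, and $\beta_k=0$. If $\bar\ep=0$ and the cone is matroidal, then the $\ell_j$ are coordinates on $\ZZ^k$ and $\bar\Lambda=2\ZZ^k$. The non-zero $u_i$ are then $4a_1,\dots,4a_k$ up to order, so $e_k(u)=\beta_k$.
\end{proof}

Put $t=\lambda_1/2-\kappa$. Corollary \ref{cor:Gm} says that $[\overline{G_m}]=\sum_j\lambda_j\Phi_j$ on the refinement, where
$$
\Phi_j=\sum_{k=0}^{g-j}(-1)^ke_k(u_2-u_1,\dots,u_g-u_1)\,(t-u_1)^{g-j-k}.
$$
We compare $\Phi_j$ with $\Psi_j:=\sum_{k=0}^{g-j}(-1)^ke_k(u)\,t^{g-j-k}$. By the projection formula
\begin{equation}\label{eq:Psi}
\rho_*\sum_j\lambda_j\Psi_j=\sum_k(-1)^k\,\rho_*e_k(u)\cdot P_{g-k}(t).
\end{equation}

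\begin{proof}[Proof of theorem \ref{thm:perf} on the matroidal locus, and for $g\le4$]
On the matroidal locus $u_1=0$, so $\Phi_j=\Psi_j$. Lemmas \ref{lm:push} and \ref{lm:good} give $\rho_*e_k(u)=\beta_k$. Thus (\ref{eq:Psi}) yields (\ref{eq:perf}). This also settles $g\le4$, since the complement of the matroidal locus has codimension at least five.
\end{proof}

\begin{rem}\label{rem:check}
In genus $4$ the correction can be tested directly. The closure of $I^{(4)}=\calA_1\times\tn^{(3)}$ has class $\iota_*\big(1\times(18\lambda_1-2\Delta)\big)$. On $\calA_3^{\op{Perf}}$ one has $\lambda_3\Delta=0$, $\lambda_1^3\Delta^3=1/720$ and $\lambda_1^2\Delta^4=0$ by \cite{vdg3}. Therefore
$$
[\overline{I^{(4)}}]\cdot\lambda_3\Delta^3=\frac1{24}\int_{\calA_3^{\op{Perf}}}(18\lambda_1-2\Delta)\,\frac{\lambda_1^2}{2}\,\Delta^3=\frac1{1920}.
$$
In (\ref{eq:part}) only the part linear in $\Delta$ contributes to this number. Indeed $\lambda_3$ vanishes in torus rank at least two, and among the powers of the normalized theta class on the universal abelian threefold only the third has non-zero pushforward \cite{vdg}. The linear part is $-(36\lambda_3+\frac{63}2\lambda_1^3)\Delta$. By (T3) we have $\lambda_3^2\Delta^4=0$ and $\lambda_1^3\lambda_3\Delta^4=-1/60480$, so we again get $1/1920$. The linear part in \cite{gh1} is $-(8\lambda_3+14\lambda_1^3)\Delta$, which gives $1/4320$.
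\end{rem}

\section{Genus 5 and 6: the non-matroidal cones}

Let $\mathsf D_n=\{x\in\ZZ^n\mid x_1+\dots+x_n\text{ even}\}$. Up to equivalence there is one non-matroidal perfect cone of dimension five, and there are three of dimension six \cite{ght1,ght2}. Identifying $\ZZ^r$ with the lattice indicated, they are
$$
\begin{array}{ll}
\sigma_n=\langle x_1^2,\dots,x_n^2\rangle&\text{on }\mathsf D_n,\quad n=5,6,\\[2pt]
\sigma_5'=\langle x_1^2,\dots,x_5^2,\tfrac14(x_1+\dots+x_5)^2\rangle&\text{on }\mathsf D_5,\\[2pt]
\sigma_5''=\langle x_1^2,\dots,x_6^2\rangle&\text{on }\mathsf D_5\oplus\ZZ .
\end{array}
$$
We put $n=6$ for $\sigma_6$, and $n=5$ for the other three.

\begin{lm}\label{lm:bad}
Let $g\le6$, and suppose that one of these cones is not good. Then $x_1,\dots,x_n$ are even, and $u_1=4\min(a_1,\dots,a_n)$. Up to order, the $u_i$ are $4a_1,\dots,4a_n$, together with one more function if $(n,g)=(5,6)$. That function is $u_1+4a_6$ if the cone is $\sigma_5''$ and $x_6$ is even, and is $u_1$ otherwise.
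\end{lm}
\begin{proof}
A coset of $2\mathsf D_n$ in $\mathsf D_n$ is determined by the parities of the coordinates, and by their sum modulo $4$. If some coordinate is odd, we can choose signs to get a representative with entries $0,\pm1$ and sum $0$ or $2$. For $\sigma_5''$ we choose $x_6\in\{0,1\}$ independently. So the cone is good in this case, and also for the zero coset.

The only remaining coset is the one containing the vectors $v_j$ with $j$-th entry $2$ and the other $n-1$ entries zero. Every $y\in\Lambda_m$ then has $x_j\ne0$ for some $j\le n$, and $x_j\ne0$ implies $Q[y]-\kappa\ge4a_j$. Equality is attained by lifts of $\pm v_j$ with the same remaining coordinate. This gives the formula for $u_1$. It also shows that the span of $\{y\mid Q[y]-\kappa\le c\}$ is a coordinate subspace, which contains the $j$-th axis exactly when $c\ge4a_j$.

If $(n,g)=(5,6)$ there is one more axis. If it is the kernel of the cone, or if the cone is $\sigma_5''$ and $x_6$ is odd, it enters the span at $c=u_1$. If the cone is $\sigma_5''$ and $x_6$ is even, it enters at $c=u_1+4a_6$.
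\end{proof}

\begin{proof}[Proof of theorem \ref{thm:perf} for $g=5,6$]
We first show that $\rho_*\Phi_j=\rho_*\Psi_j$. For $j=0$ we have $\Phi_0=\Psi_0=\prod_i(t-u_i)$. For $j>0$ the difference $\Phi_j-\Psi_j$ is a polynomial in $t$. Its coefficients are piecewise polynomials of degree at most $g-j$ which vanish on good cones. Those of degree at most four push forward to zero by lemma \ref{lm:push}. There remains the constant coefficient for $g=6$ and $j=1$, namely
$$
e_5(u)-u_2\cdots u_6=u_1\,e_4(u_2,\dots,u_6).
$$
By lemma \ref{lm:bad} it agrees with $u_1\beta_4$ on all cones of dimension at most five. So it pushes forward to zero, by lemma \ref{lm:push} and (\ref{eq:exc}). Hence the class of the closure of $G_m$ in $X$ is (\ref{eq:Psi}).

As before, $\rho_*e_k(u)=\beta_k$ for $k\le4$. Let $g=5$. The exception in lemma \ref{lm:good} cannot occur for $k=g$, since $\ep\ne0$. On a cone which is not good, lemma \ref{lm:bad} gives $e_5(u)=4^5a_1\cdots a_5=\beta_5$. Thus $\rho_*e_5(u)=\beta_5$, and the theorem follows.

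Let $g=6$. Let $\alpha$ be the piecewise polynomial obtained by summing $4^5a_1\cdots a_5$ over the faces of type $\sigma_5$. By lemmas \ref{lm:good} and \ref{lm:bad} we have $e_6(u)=\beta_6+u_1\alpha$ on all cones of $X$. So $\rho_*e_6(u)=\beta_6$ by (\ref{eq:exc}). Similarly $e_5(u)=\beta_5+u_1\beta_4$ on all cones of dimension at most five, except possibly on $\sigma_5$ with $\bar\ep=0$. Hence $\rho_*e_5(u)-\beta_5$ is a combination of closed strata $Y\subset X$ of this last type. In (\ref{eq:Psi}) it is multiplied by $P_1(t)=\frac32\lambda_1-\kappa$. It therefore suffices to show that this class vanishes on each such $Y$.

As in the proof of proposition \ref{prop:chern}, the forms $x_1,\dots,x_5$ define a surjection $\EE|_Y\to\calO_Y^5$. Its kernel $K$ is a line bundle of class $\lambda_1$. Regard $F_m$ as a section of $\EE\otimes L(-\kappa)$, and restrict it to $Y$. Only the terms of (\ref{eq:F}) with $x_1=\dots=x_5=0$ survive. So we obtain a section of $K\otimes L(-\kappa)$, a line bundle of class $\frac32\lambda_1-\kappa$. In torus rank five this section is the derivative at the origin of the odd theta function of genus one, which is non-zero. On the strata of type $\sigma_5''$ it consists of the two equal non-zero terms with $x_6=\pm1$. The section thus has no zeroes on $Y$, and the line bundle is trivial.
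\end{proof}

\end{document}
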